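\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}
\newtheorem{lemma}{\sc Lemma}
\newtheorem{proposition}{\sc Proposition}
\newtheorem*{HypM}{Hypothesis (M)}
\newtheorem*{HypR}{Hypothesis (R)}
\theoremstyle{remark}
\newtheorem{remark}{\sc Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\w}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\kS}{\mathfrak S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\lev}[1]{\langle #1\rangle}

\begin{document}

\title[An a.s.\ invariance principle for ballistic RWRE]
{An almost sure invariance principle for ballistic random walks in a random environment under a second moment hypothesis}
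\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a directionally transient random walk in an i.i.d.\ random environment in dimension two or higher. We prove that an invariance principle holds in almost every environment as soon as the regeneration increments have a finite second moment. The steps may be unbounded, and ellipticity is replaced by a minimal nondegeneracy condition. For bounded steps we show that the moment hypothesis is also necessary. Thus for ballistic walks with bounded steps the annealed and the quenched invariance principles are equivalent.
\end{abstract}

\maketitle

\section{Introduction}

A random walk in a random environment is a Markov chain on $\Z^d$ whose transition probabilities are themselves drawn at random. An environment is a stochastic matrix $\w=(\pi_{xy})_{x,y\in\Z^d}$, and the lattice acts on environments by $\pi_{xy}(T_z\w)=\pi_{x+z,y+z}(\w)$. Throughout, $\w$ has a law $\PP$, with expectation $\EE$, under which the probability vectors $\w_x=(\pi_{x,x+z})_{z\in\Z^d}$ are i.i.d. The \emph{quenched law} $P_x^\w$ is the law of the chain $(X_n)_{n\ge0}$ with transition matrix $\w$ and $X_0=x$. The \emph{annealed law} is $P_x=P_x^\w\,\PP(d\w)$, a measure on paths and environments. The corresponding expectations are $E_x^\w$ and $E_x$.

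Fix a unit vector $\hat u\in\R^d$ and call $\lev x=x\cdot\hat u$ the \emph{level} of $x$. We assume that
\begin{equation}\label{trans}
P_0\bigl(\lev{X_n}\to\infty\bigr)=1.
\end{equation}
The walk \emph{backtracks} at time $\beta=\inf\{n:\lev{X_n}<\lev{X_0}\}$. We call $n\ge0$ a \emph{ladder time} if $\lev{X_k}<\lev{X_n}$ for all $k<n$, and a \emph{regeneration time} if in addition $\lev{X_k}\ge\lev{X_n}$ for all $k>n$. Under \eqref{trans}, $p=P_0(\beta=\infty)$ is positive and there are infinitely many positive regeneration times $\tau_1<\tau_2<\cdots$. The pieces of path between consecutive ones are i.i.d., and are distributed as the initial piece is under
\[P_+=P_0(\,\cdot\,|\,\beta=\infty).\]
This is the structure found by Sznitman and Zerner \cite{SZ}. Put $\tau=\tau_1$ and $\rho=\tau+\max_{k\le\tau}|X_k|$. Our hypotheses are the following (M for moment, R for regularity).

\begin{HypM}
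$E_+(\rho^2)<\infty$.
\end{HypM}

\begin{HypR}
The set $\cJ=\{z:\EE(\pi_{0z})>0\}$ is not contained in a line through the origin, and there are distinct nonzero $z,z'$ with $\PP(\pi_{0z}\pi_{0z'}>0)>0$.
\end{HypR}

Hypothesis (M) is the usual condition for the annealed invariance principle \cite{Sz}. For bounded steps it reads $E_0[(\tau_2-\tau_1)^2]<\infty$. Hypothesis (R) is that of \cite{RS09}. It excludes one-dimensional walks and walks whose route is dictated by the environment, and it cannot be dropped; see the discussion in \cite{RS09}. Under (M) define
\[
v=\frac{E_+(X_\tau)}{E_+(\tau)},\qquad \xi=X_\tau-\tau v,\qquad
\mathfrak D=\frac{E_+(\xi\xi^t)}{E_+(\tau)},
\]
and consider, in the Skorohod space $D_{\R^d}([0,\infty))$, the processes
\begin{equation}\label{Bn}
B_n(t)=\frac{X_{[nt]}-[nt]v}{\sqrt n},\qquad
\widetilde B_n(t)=\frac{X_{[nt]}-E_0^\w(X_{[nt]})}{\sqrt n}.
\end{equation}

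\begin{theorem}\label{main}
Let $d\ge2$ and assume \eqref{trans}, {\rm(M)} and {\rm(R)}. Then, for $\PP$-a.e.\ $\w$, the law of $B_n$ under $P_0^\w$ converges weakly to that of a Brownian motion with diffusion matrix $\mathfrak D$. If also $E_0(\rho)<\infty$, then $n^{-1/2}\max_{k\le n}|E_0^\w(X_k)-kv|\to0$ $\PP$-a.s., and $\widetilde B_n$ has the same limit.
\end{theorem}

When the steps are bounded, nothing weaker than (M) will do.

\begin{theorem}\label{equiv}
Let $d\ge2$ and assume \eqref{trans}, {\rm(R)}, and that $\cJ$ is finite. The following are equivalent.
\begin{enumerate}
\item[(a)] For some $s>0$, the variables $n^{-1/2}(\lev{X_n}-ns)$ are tight under $P_0$.
\item[(b)] For some $v$ with $\lev v>0$, $B_n$ converges weakly under $P_0$ to a Brownian motion.
\item[(c)] For some $v$ with $\lev v>0$ and $\PP$-a.e.\ $\w$, $B_n$ converges weakly under $P_0^\w$ to a Brownian motion whose law does not depend on $\w$.
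\item[(d)] $E_0[(\tau_2-\tau_1)^2]<\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
In a space-time environment the first coordinate increases by one at each step. With $\hat u=e_1$ one then has $\tau_k=k$ and $\rho=1+|X_1|$. Hypotheses (M) and (R) become $E_0|X_1|^2<\infty$ and $\PP(\sup_z\pi_{0z}<1)>0$, and Theorem \ref{main} becomes the theorem of Rassoul-Agha and Sepp\"al\"ainen \cite{RS05}. For general walks with unbounded steps we prove that (M) is sufficient, but we do not prove that it is necessary.
\end{remark}

Outside the space-time case, earlier quenched results ask for more than the annealed one does. Bolthausen and Sznitman \cite{BS} treated non-nestling walks with small noise in $d\ge4$. In \cite{RS07} the walk is non-nestling, has a forbidden direction, and its step has $2+\eps$ moments uniformly in $\w$. For bounded steps, \cite{RS09} assumes (R) and more than $176d$ moments of $\tau_1$. Berger and Zeitouni \cite{BZ} studied uniformly elliptic nearest-neighbor walks. They need two moments of $\tau_2-\tau_1$ in $d\ge5$ (and a small moment of $\tau_1$), more than eight in $d=4$, and forty in $d=2,3$. The result closest to ours is that of Bouchet, Sabot and dos Santos \cite{BSS}. They assume bounded steps, (R), Sznitman's condition $(T)_\gamma$, which is a stretched exponential moment of $\max_{k\le\tau_1}|X_k|$, and $E_0[\tau_1^2(\log\tau_1)^m]<\infty$ for some $m>1+1/\gamma$. Theorem \ref{main} removes the logarithm, condition $(T)_\gamma$, and the bound on the steps.

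Two related works go in other directions. Space-time environments that are dependent in space are studied in \cite{JR}, and are not covered here. The recent preprint \cite{OAI} derives a positive speed from \eqref{trans} for uniformly elliptic nearest-neighbor walks. Its proof includes a quenched Gaussian approximation in $\PP$-probability along selected scales. We make no use of it.

As in \cite{BS}, we show that the variances of certain quenched expectations are summable along a geometric sequence. As in \cite{RS07,RS09,BZ,BSS}, we bound the variance by revealing the environment in the order of levels, which leads to two walks in a common environment. Comparing these with independent walks, and bounding from below the chance that they escape from each other, are also ideas from \cite{BZ,RS09}. There are two main differences. We reveal the environment in very thick layers and treat each size of regeneration increment separately. An increment of size $\rho\le\sqrt n$ then contributes $\rho^2(\rho/\sqrt n)^{1/8}$ to the variance, and this is summable under exactly two moments. Also, we control the two walks by a last exit decomposition, with no joint regeneration times.

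Section \ref{regen} collects facts on regeneration, and Section \ref{criterion} reduces Theorem \ref{main} to a variance bound. Section \ref{two} studies the two walks, Section \ref{variance} proves the bound, and Section \ref{bounded} proves Theorem \ref{equiv}. Constants $c,C\in(0,\infty)$ may change from line to line. We write $\gamma_t=\inf\{n:\lev{X_n}\ge t\}$ and $\kS_t=\sigma(\w_x:\lev x<t)$.

\section{Regeneration}\label{regen}

We recall the construction of \cite{SZ}, which needs neither ellipticity nor bounded steps. The quenched probability of a finite path involves $\w_x$ only at sites $x$ from which a step is taken. This gives the following property.
\begin{enumerate}
\item[(F)] Let $\sigma$ be a stopping time that is a ladder time when finite. Given the path up to $\sigma$ and the environment strictly below level $\lev{X_\sigma}$, the rest of the environment is i.i.d.\ with its original law. In particular, $\sigma$ is a regeneration time with conditional probability $p$.
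\end{enumerate}
If $p$ were zero, the walk would backtrack from every site and \eqref{trans} would fail. So $p>0$, and repeated trials at ladder times show that all $\tau_k$ are finite.

Set $\tau_0=0$. The $k$th \emph{slab} is the path on $[\tau_{k-1},\tau_k]$, translated to start at the origin. Its width $\lev{X_{\tau_k}-X_{\tau_{k-1}}}$ is denoted by $W_k$, and $\xi_k,\rho_k$ are the values of $\xi,\rho$ on it. Write $W=W_1$. Then $0<W\le\rho$ and $|\xi|\le C\rho$. Let
\[
S_n=\xi_1+\dots+\xi_n,\qquad \w^{(k)}=T_{X_{\tau_k}}\w,\qquad P_+^\w=P_0^\w(\,\cdot\,|\,\beta=\infty).
\]
If $x_{0,n}=(x_0,\dots,x_n)$ is a possible value of the path up to $\tau_k$, then
\[
P_0^\w\bigl(X_{0,\tau_k}=x_{0,n},\ X_{\tau_k+\cdot}\in A\bigr)
=P_0^\w(X_{0,n}=x_{0,n})\,P_{x_n}^\w(A,\ \beta=\infty).
\]
The two factors depend on complementary half-spaces. So, for a stopping time $\kappa$ of the sequence of slabs, the following hold under $P_+$, and under $P_0$ if $\kappa\ge1$.
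\begin{enumerate}
\item[(R1)] Given $\w$ and the first $\kappa$ slabs, the translated path after $\tau_\kappa$ has law $P_+^{\w^{(\kappa)}}$.
\item[(R2)] This path and the part of $\w^{(\kappa)}$ at nonnegative levels have the joint law given by $P_+$, independently of the first $\kappa$ slabs. If $\tau_\kappa$ is the first regeneration time at a level $\ge t$, the independence extends to $\kS_t$.
\end{enumerate}
For $t>0$ let $N(t)=\min\{k:\lev{X_{\tau_k}}\ge t\}$. We say that slab $N(t)$ \emph{covers} $t$. By elementary renewal theory, under $P_0$ or $P_+$,
\begin{equation}\label{renewal}
E\,\#\{k:\lev{X_{\tau_k}}\in[t,t+h]\}\le C(1+h)\qquad(t\in\R,\ h\ge0).
\end{equation}

\begin{lemma}\label{tails}
Under {\rm(M)}, for $s,t\ge1$,
\[P_+(\rho_{N(t)}>s)\le C/s\qquad\text{and}\qquad P_0(\gamma_t<\beta<\infty)\le C/t.\]
\end{lemma}

\begin{proof}
Sum over the index of the covering slab and use \eqref{renewal}. This bounds both $P_+(\rho_{N(t)}>s)$ and $P_0(N(t)\ge2,\rho_{N(t)}>s)$ by $CE_+(1+W;\rho>s)\le C/s$.

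By (F), $P_0(\gamma_t<\beta<\infty)$ is also the probability that the walk restarted at $\gamma_u$ gains at least $t$ levels and then backtracks for the first time. On this event the slab covering $u$ has width greater than $t$. So the probability is at most $P_0(N(u)=1)+C/t$. Let $u\to\infty$.
\end{proof}

\section{Quenched invariance principle under a variance bound}\label{criterion}

Define
\[
\delta(n)=n^{-1/320}+E_+\Bigl[\rho^2\min\bigl\{(\rho/\sqrt n)^{1/8},\ \sqrt n/\rho\bigr\}\Bigr].
\]
The sum of the minimum over $n=1,2,4,\dots$ is bounded uniformly in $\rho$. Hence (M) gives
\begin{equation}\label{summable}
\sum_{j\ge0}\delta(2^j)<\infty.
\end{equation}
Also, $\delta(k)\le C\delta(n)$ when $k/n$ stays in a compact subset of $(0,\infty)$, and $\sqrt n\,E_+(\rho;\rho>\sqrt n)\le\delta(n)$. For $\theta\in\R^d$ let
\[\psi_n^\w(\theta)=E_+^\w\bigl(e^{i\theta\cdot S_n/\sqrt n}\bigr),\qquad \psi_n(\theta)=E_+\bigl(e^{i\theta\cdot S_n/\sqrt n}\bigr).\]

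\begin{theorem}\label{crit}
Assume \eqref{trans} and {\rm(M)}. Suppose that, uniformly for $\theta$ in bounded sets,
\begin{equation}\label{var}
E_+|\psi_n^\w(\theta)-\psi_n(\theta)|^2\le C\delta(n).
\end{equation}
Then the conclusions of Theorem \ref{main} hold.
\end{theorem}

We begin with a quenched maximal inequality for $M_n=n^{-1/2}\max_{j\le\tau_n}|X_j-jv|$.

\begin{lemma}\label{maximal}
Under the assumptions of Theorem \ref{crit}, there are a constant $C_1$ and functions $e_n(\w)\ge0$ with $E_+(e_n)\le C\delta(n)$ such that, for all integers $J\ge0$,
\[E_+^\w\bigl[(M_n-C_1(J+1))^+\bigr]\le C_12^{-J}+e_n(\w).\]
\end{lemma}

\begin{proof}
Apply the inequality $P(|Z|>2/u)\le u^{-1}\int_{-u}^u(1-\mathrm{Re}\,Ee^{isZ})\,ds$ under $P_+^\w$ to each coordinate of $S_k/\sqrt k$. Since $1-\mathrm{Re}\,\psi_k(\theta)\le C|\theta|^2$, we can fix $u$ so that the $d$ right-hand sides, computed with $\psi_k$, add up to at most $1/16$. By \eqref{var} and Chebyshev's inequality there is then an $A_0$ such that
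\[G_k=\{\w:P_+^\w(|S_k|>A_0\sqrt k)>1/8\}\quad\text{satisfies}\quad P_+(G_k)\le C\delta(k).\]
Take $A\ge3A_0$ and let $\sigma$ be the first $k$ with $|S_k|>A\sqrt n$. By Kolmogorov's inequality we may assume $P_+(\sigma\le n)\le1/2$. If $\sigma\le n$, then either $|S_{2n}|>A_0\sqrt{2n}$ or $|S_{2n}-S_\sigma|>A_0\sqrt{2n-\sigma}$. By (R1),
\[P_+^\w(\sigma\le n)\le\tfrac14+\ind_{G_{2n}}(\w)+P_+^\w\bigl(\sigma\le n,\ \w^{(\sigma)}\in G_{2n-\sigma}\bigr).\]
By (R2) the last two terms have mean at most $C\delta(n)$. Therefore the event $G=\{\w:P_+^\w(\sigma\le n)>1/2\}$ has $P_+(G)\le C\delta(n)$.

Let $\sigma_0=0$, let $\sigma_{j+1}$ be the first $k>\sigma_j$ with $|S_k-S_{\sigma_j}|>A\sqrt n$, and let $\nu=\max\{j:\sigma_j\le n\}$. Put $f_j(\w)=P_+^\w(\nu\ge j,\ \w^{(\sigma_j)}\in G)$. Then (R1) and (R2) give
\[P_+^\w(\nu\ge j+1)\le\tfrac12P_+^\w(\nu\ge j)+f_j,\qquad E_+(f_j)\le2^{-j}P_+(G).\]
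Iterating and summing over $j>J$, we get $E_+^\w(\nu-J)^+\le2^{-J}+2\sum_jf_j$. Finally,
\[M_n\le C_1(\nu+1)+Cn^{-1/2}\sum_{k\le n}\rho_k\ind\{\rho_k>\sqrt n\},\]
and the last term has $P_+$-mean at most $C\delta(n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Let $\widehat S_n(t)=S_{[nt]}/\sqrt n$. At first $n$ runs through the powers of $2$. By \eqref{summable}, nonnegative variables with mean $O(\delta(n))$ then tend to zero a.s.

Fix rationals $0=s_0<\dots<s_l$ and rational vectors $\theta_1,\dots,\theta_l$. Put $k_j=[ns_j]-[ns_{j-1}]$ and $\theta_j'=\theta_j\sqrt{k_j/n}$. Removing the increments one at a time with (R1), starting from the last, gives
\begin{multline*}
\Bigl|E_+^\w\prod_{j=1}^le^{i\theta_j\cdot(\widehat S_n(s_j)-\widehat S_n(s_{j-1}))}-\prod_{j=1}^l\psi_{k_j}(\theta_j')\Bigr|\\
\le\sum_{j=1}^lE_+^\w\bigl|\psi_{k_j}^{\w^{([ns_{j-1}])}}(\theta_j')-\psi_{k_j}(\theta_j')\bigr|.
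\end{multline*}
By (R2) and \eqref{var} the right-hand side has second moment $O(\delta(n))$. So a.s.\ these quenched characteristic functions converge to those of a Brownian motion with matrix $E_+(\xi\xi^t)$.

For tightness, fix a rational $h>0$ and put $k=[hn]+1$. For each $i$, Lemma \ref{maximal} and (R1) give
\[
P_+^\w\Bigl(\max_{j\le k}|S_{ik+j}-S_{ik}|>(C_1(J+1)+1)\sqrt k\Bigr)\le C_12^{-J}+E_+^\w\bigl[e_k(\w^{(ik)})\bigr].
\]
The last term tends to zero a.s. Given $\eta>0$, take $J$ of order $\eta/\sqrt h$ and sum over the $O(1/h)$ blocks that meet a bounded time interval. The upper limit of the probability that $\widehat S_n$ moves by more than $\eta$ in one of these blocks is at most $Ch^{-1}2^{-c\eta/\sqrt h}$, which vanishes as $h\to0$. Thus, for $P_+$-a.e.\ $\w$, $\widehat S_n$ converges weakly under $P_+^\w$ to the Brownian motion, along powers of $2$.

For general $n$, let $n'\in[n,2n)$ be a power of $2$. Then $\widehat S_n(t)=\sqrt{n'/n}\,\widehat S_{n'}(tn/n')$. Passing to subsequences along which $n/n'$ converges and using Brownian scaling, we get convergence along all $n$.

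We have $\tau_k/k\to E_+(\tau)$ and $n^{-1/2}\max_{k\le n}\rho_k\to0$ $P_+$-a.s., hence $P_+^\w$-a.s.\ for a.e.\ $\w$. A time change now shows that under $P_+^\w$, $B_n$ converges to the Brownian motion with matrix $\mathfrak D$. Under $P_0^\w$, the path after $\tau_1$ has law $P_+^{\w^{(1)}}$ given the first slab, and by (R2) $\w^{(1)}$ a.s.\ avoids the exceptional set. The first slab is finite and does not affect the limit. This proves the first assertion.

Suppose now that $E_0(\rho)<\infty$. We have $\sup_{t\le1}|B_n(t)|\le C\rho/\sqrt n+\sqrt2M'_{n'}$, where $M'_{n'}$ is $M_{n'}$ evaluated on the path after $\tau_1$. Since $E_0^\w[e_{n'}(\w^{(1)})]\to0$ a.s., Lemma \ref{maximal} shows that these suprema are uniformly integrable under $P_0^\w$, for a.e.\ $\w$. By Skorohod's representation, $B_n$ can be coupled with its limit so that their uniform distance on $[0,1]$ tends to zero in $L^1$. Hence $\sup_{t\le1}|E_0^\w B_n(t)|\to0$.
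\end{proof}

\section{On two walks in a common environment}\label{two}

In this section and the next we assume \eqref{trans}, (M) and (R). Fix $a\in\cJ$ with $\lev a>0$, and $b\in\cJ\setminus\R a$. For large $m$, the path made of $m$ steps $a$, one step $b$ and $m$ steps $a$ is self-avoiding, does not backtrack, and ends at a ladder time. So under $P_+$ each of $a$ and $2ma+b$ has a positive probability of being a regeneration point, and $X_\tau$ is not a.s.\ in $\R v$. Consequently the space of linear functionals vanishing at $v$ has a basis $\lambda_1,\dots,\lambda_{d-1}$ with $E_+[\lambda_i(\xi)^2]>0$ for each $i$. Define
\[\|y\|=\max_i|\lambda_i(y)|,\qquad \Delta(y)=1+\|y\|+|\lev y|^{1/2}.\]
The seminorm $\|\cdot\|$ vanishes exactly on $\R v$. Since $\lev v>0$, $\Delta(y)\to\infty$ as $|y|\to\infty$.

Let $P_{x,x'}=(P_x^\w\otimes P_{x'}^\w)\,\PP(d\w)$ be the law of two walks $X,X'$ in a common environment. Primes refer to the second walk. Put
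\[Y_t=X_{\gamma_t}-X'_{\gamma'_t},\qquad O_t=\max\{\lev{X_{\gamma_t}},\lev{X'_{\gamma'_t}}\}-t.\]
Let $\cF_t$ be generated by $\kS_t$ and the paths up to $\gamma_t$ and $\gamma_t'$. As in (F), given $\cF_t$ the environment at levels $\ge t$ has its original law. The next proposition says that the walks are seldom close.

\begin{proposition}\label{apart}
There is a constant $C$ with the following property. Let $\ell,h\ge1$ be integers, let $s\ge1$, and let $\bar P$ be a probability measure with an $\cF_\ell$-measurable density relative to $P_{0,0}$. Then
\[\sum_{t=\ell+1}^{\ell+h}\bar E\bigl[\Delta(Y_t)^{-1/4};\,O_t\le s\bigr]\le C\bigl(h^{7/8}+sh^{3/4}\bigr).\]
\end{proposition}

The proof rests on an escape estimate. What matters is that the exponent $3/2$ below is less than $2$.

\begin{lemma}\label{escape}
There are $c,C_0$ with the following property. Let $x,x'\in\Z^d$, $\Delta=\Delta(x-x')$, $t_0=\min\{\lev x,\lev{x'}\}$ and $h\ge1$. With $P_{x,x'}$-probability at least $c\min\{1,\Delta/\sqrt h\}^{3/2}$, neither walk backtracks before reaching level $t_0+h$, and
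\[\Delta(Y_u)>2\Delta\qquad\text{for all }u\in[t_0+C_0\Delta^2,\,t_0+h].\]
\end{lemma}

\begin{proof}
Let $P^{\rm ind}$ be the law of two independent annealed walks from $x$ and $x'$, each conditioned never to backtrack. Let $E$ be an event determined by the paths up to level $t^+$. Suppose that on $E$ the walks have no common site before $\gamma_{t^+}$ and $\gamma'_{t^+}$. Annealed weights of disjoint paths multiply, so
\begin{equation}\label{compare}
P_{x,x'}(E)=(P_x\otimes P_{x'})(E)\ge p^2P^{\rm ind}(E).
\end{equation}
We use two facts about $P^{\rm ind}$. First, by Donsker's theorem and (M), under $P_+$ the process $u\mapsto r^{-1}\lambda_i(X_{\gamma_{r^2u}})$ converges as $r\to\infty$ to a Brownian motion with variance $E_+[\lambda_i(\xi)^2]/E_+(W)>0$. Also, the slabs met in $O(r^2)$ levels have $\max\rho_k=o(r)$ in probability. Second, a site of level $u$ on the path of $X$ lies in a slab that also contains $X_{\gamma_u}$, and likewise for $X'$. So a common site of level $u$ forces $\|Y_u\|$ to be at most a constant times the largest $\rho_k$ involved.

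Call a pair of sites \emph{$(t,r)$-separated} if both levels lie in $[t,t+r]$ and their difference has $\|\cdot\|\ge r$.

\smallskip
\emph{Step 1: one scale.} There are $K\ge2$ and $r_*$ such that, for $r\ge r_*$ and $(t,r)$-separated $(x,x')$, the following has $P_{x,x'}$-probability at least $K^{-3/2}$. The walks reach level $t^+=t+K^2r^2$ without backtracking, they enter it at a $(t^+,Kr)$-separated pair, and $\|Y_u\|\ge r/2$ for all $u\in[t,t^+]$.

To see this, choose $\lambda=\pm\lambda_i$ with $\lambda(x-x')\ge r$. Under $P^{\rm ind}$, the process $r^{-1}\lambda(Y_{t+r^2u}-(x-x'))$ converges to a nondegenerate Brownian motion $B$, uniformly over such starting pairs. By reflection,
\[P\Bigl(\min_{u\le K^2}B(u)>-\tfrac12,\ B(K^2)>K\Bigr)=P\bigl(K<B(K^2)<K+1\bigr)\ge c/K.\]
Suppose that the rescaled process behaves in this way and all slabs involved have $\rho_k\le\eps r$, with $\eps$ small. Then the paths are disjoint and have the required properties. By \eqref{compare} the probability is at least $p^2c/(2K)$ for large $r$. Fix $K$ so that this exceeds $K^{-3/2}$.

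\smallskip
\emph{Step 2: the start.} There are $c_0,C_0$ such that for all $x,x'$ one can find $t_1\in[t_0,t_0+C_0\Delta^2]$ and $r_1\ge\max\{4\Delta,r_*\}$ with the following property. With probability at least $c_0$, the walks reach level $t_1$ without backtracking and enter it at a $(t_1,r_1)$-separated pair.

For large $\Delta$ take $t_1=t_0+2\Delta^2$ and $r_1=4\Delta$. Say $\lev x\le\lev{x'}$, and consider any sequence of pairs with $\Delta\to\infty$. Along a subsequence, and for a suitable $i$,
\[\lev{x'-x}/\Delta^2\to h_*\in[0,1],\qquad \lambda_i(x-x')/\Delta\to y_*,\qquad (h_*,y_*)\ne(0,0).\]
Under $P^{\rm ind}$, the process $\Delta^{-1}\lambda_i(Y_{t_0+\Delta^2u})$ then converges to $y_*+B(u)-B'((u-h_*)^+)$, with independent nondegenerate Brownian motions $B,B'$. With positive probability this limit stays away from zero on $[h_*,2]$ and exceeds $4$ in absolute value at time $2$. Common sites can only occur at levels $\ge\lev{x'}$. So \eqref{compare} gives a positive lower limit along the subsequence. This proves the claim for all $\Delta$ above some $\Delta_0$. Only finitely many differences $x-x'$ have $\Delta\le\Delta_0$, and for these the claim follows from Lemma \ref{separate} in the Appendix.

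\smallskip
\emph{Step 3: iteration.} Put $t_{j+1}=t_j+K^2r_j^2$ and $r_{j+1}=Kr_j$. The event in Step 1 forbids backtracking, so its quenched probability depends only on the environment at levels $\ge t$. We can therefore apply Step 1 conditionally on $\cF_{t_1},\cF_{t_2},\dots$ in turn. Level $t_0+h$ is passed after $J$ applications, where $K^J\le K\max\{1,\sqrt h/\Delta\}$. All of them succeed with probability at least $c_0K^{-3J/2}$, and then $\|Y_u\|\ge r_1/2\ge2\Delta$ for $u\in[t_1,t_0+h]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apart}]
Let $q\le\sqrt h$ be a power of $2$. For $\ell<t\le\ell+h$ define
\begin{align*}
H_t&=\{q\le\Delta(Y_t)<2q,\ O_t\le s\},\\
H_t^*&=H_t\cap\{\Delta(Y_u)\ge2q\text{ for all }u\in[t+s+4C_0q^2,\,t+h]\}.
\end{align*}
Conditional laws given $\cF_t$ are the same under $\bar P$ and $P_{0,0}$. So Lemma \ref{escape} gives $\bar P(H_t^*)\ge c(q/\sqrt h)^{3/2}\bar P(H_t)$. If $H_t^*$ and $H_{t'}^*$ both occur, then $|t-t'|<s+4C_0q^2$. Hence
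\[\sum_t\bar P(H_t)\le C(s+q^2)(\sqrt h/q)^{3/2}.\]
Multiply by $q^{-1/4}$ and sum over $q$. The result is at most $C(sh^{3/4}+h^{7/8})$. The terms with $\Delta(Y_t)>\sqrt h$ contribute at most $h^{7/8}$.
\end{proof}

\section{The variance bound}\label{variance}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{crit} it is enough to prove \eqref{var}, and only for large $n$. Constants may depend on a bound for $|\theta|$. Let $w=E_+(W)$ and
\[m=[n^{1/20}],\qquad \ell=[wn/m],\qquad r=[\ell/w-\ell^{2/3}],\qquad t_i=u+i\ell\quad(0\le i\le m).\]
The offset $u\in\{\ell+1,\dots,2\ell\}$ is chosen in Step 3. The estimates before that are uniform in $u$.

\smallskip
\emph{Step 1: blocks.} Put $N_i=N(t_i)$, $c_n=E_+(\xi;\rho\le\sqrt n)$, and
\[\eta_i=\sum_{k=N_i+1}^{N_i+r}\bigl(\xi_k\ind\{\rho_k\le\sqrt n\}-c_n\bigr).\]
Let $\cG$ be the event that $N_0\le4\ell/w$ and that, for all $i<m$,
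\begin{enumerate}
\item[(i)] $\rho_{N_i}\le n^{1/8}$;
\item[(ii)] $N_i+r<N_{i+1}\le N_i+r+3\ell^{2/3}$;
\item[(iii)] during the $[3\ell^{2/3}]$ slabs after $\tau_{N_i+r}$, the process $X_j-jv$ stays within $\ell^{2/5}$ of its value at $\tau_{N_i+r}$.
\end{enumerate}
Under $P_+$, the bound on $N_0$ fails with probability $O(1/\ell)$. For each $i$, (i) fails with probability $O(n^{-1/8})$ by Lemma \ref{tails}. Chebyshev's inequality for the widths shows that (i) holds and (ii) fails with probability $O(\ell^{-1/3})$. Kolmogorov's inequality and a union bound on the $\rho_k$ show that (iii) fails with probability $O(\ell^{-2/15})$. Since $\ell$ is of order $n^{19/20}$,
\begin{equation}\label{good}
P_+(\cG^c)\le Cmn^{-1/8}.
\end{equation}
On $\cG$ we have $|N_m-n|\le C\ell$. The difference $S_n-\sum_{i<m}\eta_i$ consists of $S_{N_0}$, $S_n-S_{N_m}$, the $m$ gaps between blocks, and the truncation errors. Doob's inequality for the first two, and (iii) for the gaps, give
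\begin{equation}\label{blocks}
\begin{split}
E_+\min\Bigl\{1,\frac{|S_n-\sum_{i<m}\eta_i|}{\sqrt n}\Bigr\}
&\le C\Bigl(\frac m{n^{1/8}}+\sqrt{\frac\ell n}+\frac{m\ell^{2/5}}{\sqrt n}+\sqrt n\,E_+(\rho;\rho>\sqrt n)\Bigr)\\
&\le C\delta(n).
\end{split}
\end{equation}

\emph{Step 2: localization.} Regeneration times depend on the whole future, so we replace $\eta_i$ by a function of the path on $[\gamma_{t_i},\gamma_{t_{i+1}}]$. Call a ladder time in this interval \emph{apparent} if the walk does not go below its level between that time and $\gamma_{t_{i+1}}$. Let $\cA_i$ be the event that
\begin{itemize}
\item $\lev{X_{\gamma_{t_i}}}\le t_i+n^{1/8}$ and there are at least $r+1$ apparent times;
\item on the stretch from $\gamma_{t_i}$ to the first apparent time, and on the stretch from the $(r+1)$th to $\gamma_{t_{i+1}}$, the walk stays within $\|\cdot\|$-distance $\sqrt\ell$ of its position at the start of the stretch.
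\end{itemize}
On $\cA_i$ the first $r+1$ apparent times delimit $r$ \emph{apparent slabs}. For a function $F$ of $r$ slabs, let $F^{(i)}$ be its value on the apparent slabs if $\cA_i$ occurs, and zero otherwise. Set
\[\eta=\sum_{k\le r}\bigl(\xi_k\ind\{\rho_k\le\sqrt n\}-c_n\bigr),\qquad \tilde\eta_i=\eta^{(i)}.\]
On $\cG$, (ii) shows that the first $r+1$ apparent times are $\tau_{N_i},\dots,\tau_{N_i+r}$. Then (i) and (iii) show that $\cA_i$ occurs. Thus
\begin{equation}\label{agree}
\tilde\eta_i=\eta_i\quad\text{for all $i<m$, on }\cG.
\end{equation}
For $\lev x\ge t_i$ write $P_x^-=P_x(\,\cdot\,|\,\kS_{t_i})$. With conditional probability $p$ the time $\gamma_{t_{i+1}}$ is a regeneration time, and then all apparent times are regeneration times. So (F) and (R2) give
\begin{equation}\label{dom}
E_x^-\bigl(F^{(i)}\bigr)\le p^{-1}E_+(F)\qquad\text{for }F\ge0.
\end{equation}

\emph{Step 3: martingale decomposition.} The conditioning in $P_+$ also involves the whole future. We replace it by
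\[P_*=P_0(\,\cdot\,|\,\gamma_\ell<\beta),\qquad P_*^\w=P_0^\w(\,\cdot\,|\,\gamma_\ell<\beta).\]
By Lemma \ref{tails}, $P_*$ and $P_+$ differ by $O(1/\ell)$ in total variation. The $\w$-marginal of $P_*$ has a $\kS_\ell$-measurable density relative to $\PP$. The two-walk law $\bar P=(P_*^\w\otimes P_*^\w)\,P_*(d\w)$ has an $\cF_\ell$-measurable density relative to $P_{0,0}$. Apply Proposition \ref{apart} with $h=m\ell$ and $s=n^{1/8}$, and average over the $\ell$ offsets. We can then fix $u$ so that
\begin{equation}\label{offset}
\sum_{i<m}\bar E\bigl[\Delta(Y_{t_i})^{-1/4};\,O_{t_i}\le n^{1/8}\bigr]\le Cn^{7/8}/\ell.
\end{equation}
Define
\[\Phi_i=\exp\Bigl(\frac{\mathrm i\,\theta}{\sqrt n}\cdot\sum_{j<i}\tilde\eta_j\Bigr),\qquad Z_i=E_*^\w(\Phi_i),\qquad \varphi=E_+\bigl(e^{\mathrm i\theta\cdot\eta/\sqrt n}\bigr).\]
Then $Z_0=1$ and $Z_i$ is $\kS_{t_i}$-measurable. For a bounded function $g$ of the path on $[\gamma_{t_i},\gamma_{t_{i+1}}]$ put
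\[D_i(g)=E_*^\w(\Phi_ig)-E_*(\Phi_ig\,|\,\kS_{t_i}).\]
By (R2), $\eta_i$ is independent of $(\Phi_i,\kS_{t_i})$ under $P_*$ and has the $P_+$-law of $\eta$. Hence
\[
Z_{i+1}=\varphi Z_i+D_i\bigl(e^{\mathrm i\theta\cdot\tilde\eta_i/\sqrt n}\bigr)+\eps_i,\qquad E_*|\eps_i|\le2P_*(\tilde\eta_i\ne\eta_i).
\]
For a single $i$, the event $\{\tilde\eta_i\neq\eta_i\}$ requires one of (i)--(iii) to fail for that $i$, so its $P_*$-probability is $O(n^{-1/8})$. The $D_i$ are martingale differences for $(\kS_{t_i})$, and $|Z_m-\varphi^m|\le2$. Therefore
\begin{equation}\label{mart}
E_*|Z_m-\varphi^m|^2\le2\sum_{i<m}E_*\bigl|D_i\bigl(e^{\mathrm i\theta\cdot\tilde\eta_i/\sqrt n}\bigr)\bigr|^2+Cmn^{-1/8}.
\end{equation}
Write $e^{\mathrm iy}=1+\mathrm iy+R(y)$, where $|R(y)|\le y^2/2$. We have $D_i(1)=0$. By Jensen's inequality and \eqref{dom}, the remainders contribute at most
\begin{equation}\label{remainder}
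Cmn^{-2}E_+|\eta|^4\le Cmn^{-2}\bigl(\ell^2+\ell E_+(\rho^4;\rho\le\sqrt n)\bigr)\le C\delta(n).
\end{equation}
It remains to prove that
\begin{equation}\label{linear}
n^{-1}\sum_{i<m}E_*|D_i(\theta\cdot\tilde\eta_i)|^2\le C\delta(n).
\end{equation}

\emph{Step 4: splitting by the size of the slabs.} Let $L_j=2^j\sqrt\ell$. For $j\ge1$ with $L_{j-1}<\sqrt n$, let $I_j=(L_{j-1},\min\{L_j,\sqrt n\}]$. Then $\theta\cdot\eta=\sum_{j\ge0}g_j$, where
\[g_0=\sum_{k\le r}\theta\cdot\bigl(\xi_k\ind\{\rho_k\le\sqrt\ell\}-c_n\bigr),\qquad g_j=\sum_{k\le r}\theta\cdot\xi_k\ind\{\rho_k\in I_j\}.\]
Put $\alpha_0=1$, $\alpha_j=E_+(\rho^2;\rho\in I_j)$ for $j\ge1$, and $V=\max_{k\le\tau_r}\|X_k\|$. We claim that
\begin{equation}\label{gj}
E_+(g_j^2)\le C\ell\alpha_j,\qquad E_+(g_j^2;V\ge y)\le C\ell\alpha_jL_j/y\quad(y>0).
\end{equation}
Since $\|v\|=0$, Kolmogorov's inequality and a union bound give $P_+(V\ge y)\le C\ell/y^2$.

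The mean of $g_0$ is $O(r\,E_+(\rho;\rho>\sqrt\ell))=O(\sqrt\ell)$, and its summands are $O(\sqrt\ell)$ with bounded variance. So $E_+(g_0^4)\le C\ell^2$, and the Cauchy--Schwarz inequality gives \eqref{gj} for $j=0$.

For $j\ge1$ we have $|g_j|\le CL_j\nu_j$, where $\nu_j=\#\{k\le r:\rho_k\in I_j\}$. This binomial variable has mean at most $C\ell\alpha_j/L_j^2\le C$. Hence $E_+(\nu_j^2)\le C\ell\alpha_j/L_j^2$, which gives the first bound. For the second we may assume that $y/L_j$ is large. Expand $\nu_j^2$ as a sum over pairs $k,k'$ with $\rho_k,\rho_{k'}\in I_j$. Deleting these slabs changes $V$ by at most $CL_j\le y/2$, and the remaining slabs are independent of them. So $E_+(\nu_j^2;V\ge y)\le C\ell y^{-2}E_+(\nu_j^2)$. Since $\ell/y^2\le L_j/y$, \eqref{gj} follows.

\smallskip
\emph{Step 5: covariances.} Fix $i,j$ and write $g=g_j^{(i)}$. By the quenched Markov property at $\gamma_{t_i}$,
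\[E_*^\w(\Phi_ig)=\sum_x\mu(x)E_x^\w(g),\qquad \mu(x)=E_*^\w(\Phi_i;X_{\gamma_{t_i}}=x),\]
and $\mu$ is $\kS_{t_i}$-measurable. With $P^-_{x,x'}=P_{x,x'}(\,\cdot\,|\,\kS_{t_i})$ it follows that
\begin{equation}\label{cov}
\begin{gathered}
E_*|D_i(g)|^2\le\bar E\,\bigl|c(X_{\gamma_{t_i}},X'_{\gamma'_{t_i}})\bigr|,\\
\text{where}\quad c(x,x')=E^-_{x,x'}(gg')-E^-_x(g)E^-_{x'}(g).
\end{gathered}
\end{equation}
By the definition of $\cA_i$, $c(x,x')=0$ unless both levels are at most $t_i+n^{1/8}$.

Let $y=\|x-x'\|$, and let $U=\max_{k\le\gamma_{t_{i+1}}}\|X_k-X_0\|$. If $U,U'<y/2$, the two paths up to level $t_{i+1}$ are disjoint. On such pairs of paths the measures $P^-_{x,x'}$ and $P^-_x\otimes P^-_{x'}$ agree. The two measures also have the same marginals. By the Cauchy--Schwarz inequality,
\[|c(x,x')|\le4\max_{z,z'\in\{x,x'\}}E_z^-(g^2;U\ge y/2)^{1/2}\,E_{z'}^-(g^2)^{1/2}.\]
On $\cA_i$ we have $U\le2\sqrt\ell+V^{(i)}$. So \eqref{dom} and \eqref{gj} give
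\[|c(x,x')|\le C\ell\alpha_j\min\{1,L_j/y\}^{1/2}\le C\ell\alpha_jL_j^{1/4}\Delta(x-x')^{-1/4}.\]
In the last step we used $\Delta(x-x')\le1+y+n^{1/16}\le3\max\{y,L_j\}$. Now \eqref{cov} and \eqref{offset} yield
\[n^{-1}\sum_{i<m}E_*\bigl|D_i\bigl(g_j^{(i)}\bigr)\bigr|^2\le C\alpha_j(L_j/\sqrt n)^{1/4}.\]
The $L_j$ form a geometric sequence bounded by $2\sqrt n$. By Minkowski's inequality and then the Cauchy--Schwarz inequality, the left-hand side of \eqref{linear} is at most
\begin{align*}
C\Bigl(\sum_j\alpha_j^{1/2}(L_j/\sqrt n)^{1/8}\Bigr)^2
&\le C\sum_j\alpha_j(L_j/\sqrt n)^{1/8}\\
&\le C(\ell/n)^{1/16}+CE_+\bigl[\rho^2(\rho/\sqrt n)^{1/8};\rho\le\sqrt n\bigr].
\end{align*}
This proves \eqref{linear}. With \eqref{mart} and \eqref{remainder} we obtain $E_*|Z_m-\varphi^m|^2\le C\delta(n)$.

\smallskip
\emph{Step 6: back to $P_+$.} Since $P_+\le p^{-1}P_*$, also $E_+|Z_m-\varphi^m|^2\le C\delta(n)$. Put $q=P_0^\w(\beta=\infty)$ and $q_*=P_0^\w(\gamma_\ell<\beta)\ge q$. Then
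\[|\psi_n^\w(\theta)-Z_m|\le E_+^\w\bigl|e^{\mathrm i\theta\cdot S_n/\sqrt n}-\Phi_m\bigr|+2(q_*-q)/q_*.\]
The first term has $P_+$-mean $O(\delta(n))$ by \eqref{good}, \eqref{blocks} and \eqref{agree}. The second has mean at most $2p^{-1}\EE(q_*-q)\le C/\ell$. The left-hand side is bounded by $2$, so its second moment is $O(\delta(n))$ as well. Thus $E_+|\psi_n^\w(\theta)-\varphi^m|^2\le C\delta(n)$. Replacing the constant $\varphi^m$ by the mean $\psi_n(\theta)$ can only decrease this expectation. This is \eqref{var}.
\end{proof}

\section{Walks with bounded steps}\label{bounded}

\begin{proof}[Proof of Theorem \ref{equiv}]
Let $r_0=\max_{z\in\cJ}|z|$. Since $\rho\le(1+r_0)\tau$, (d) is the same as (M). So (d) implies (c) by Theorem \ref{main}. Clearly (c) implies (b), and (b) implies (a). We assume (a) and prove (d). Hypothesis (R) plays no role in this part.

Put $V_n=\lev{X_n}-ns$. Under $P_+$, $V_{\tau_k}$ is a sum of $k$ independent copies of $\zeta=W-s\tau$. Since $P_+\le p^{-1}P_0$, $V_n/\sqrt n$ is tight under $P_+$ too.

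\smallskip
\emph{Step 1: $E_+(\tau)<\infty$, $E_+(\zeta)=0$ and $E_+(\zeta^2)<\infty$.} We first use a standard counting argument (compare \cite{Ze}). The times $\gamma_{jr_0}$, $j\ge1$, are distinct, and each is a regeneration time with $P_0$-probability $p$. So the elementary renewal theorem gives $E_+(W)\le r_0/p$. If $E_+(\tau)$ were infinite, the strong law would give $\lev{X_n}/n\to0$, contradicting (a).

Given $\eta\in(0,1/2)$, choose $A$ with $P_+(|V_j|>A\sqrt j)\le\eta$ for all $j\ge1$. Let $\sigma$ be the first $k$ with $|V_{\tau_k}|>3A\sqrt n$. Given $\tau_\sigma\le n$, (R2) shows that $|V_{2n}-V_{\tau_\sigma}|\le A\sqrt{2n}$ with probability at least $1-\eta$. In that case $|V_{2n}|>A\sqrt{2n}$. Hence $P_+(\tau_\sigma\le n)\le2\eta$. Since $\tau_k/k\to E_+(\tau)$, the variables $V_{\tau_k}/\sqrt k$ are tight. For i.i.d.\ sums this forces mean zero and finite variance, by the converse to the central limit theorem.

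\smallskip
\emph{Step 2: large deviations are summably rare.} Let
\[G_n=\bigl\{|V_j|\le\tfrac s{100}\max\{j,n\}\text{ for all }j\ge0\bigr\}.\]
We claim that
\begin{equation}\label{complete}
\sum_nP_+(G_n^c)<\infty.
\end{equation}
We use the Hsu--Robbins theorem in its maximal form (see \cite{BK}): partial sums $U_k$ of i.i.d.\ variables with mean zero and finite variance satisfy, for every $\eta>0$,
\begin{equation}\label{HR}
\sum_nP\bigl(|U_k|\ge\eta\max\{k,n\}\text{ for some }k\bigr)<\infty.
\end{equation}
Let $j'\le j<j''$, where $j'$ and $j''$ are consecutive ladder times. Then
\[|V_j-V_{j'}|\le(r_0+s)(j-j'),\qquad V_{j''}-V_{j'}\le r_0-s(j-j').\]
Hence $|V_j|\le C(1+|V_{j'}|+|V_{j''}|)$. There are at most $j+1$ positive ladder times up to $j''$. So there is an $\eta>0$ such that, for large $n$, on $G_n^c$ there is a $k$ for which $|V|\ge\eta\max\{k,n\}$ at the $k$th positive ladder time. Let $\sigma$ be the first such ladder time. By (F),
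\[
P_+(G_n^c)\le p^{-1}P_0(\sigma<\beta)=p^{-1}P_+(\sigma\text{ is a regeneration time}).
\]
If the $k$th positive ladder time is $\tau_{k'}$, then $k'\le k$. So the last event is contained in that of \eqref{HR} with $U_k=V_{\tau_k}$, and \eqref{complete} follows.

\smallskip
\emph{Step 3: the height gained before backtracking.} Let $M=\max_{k<\beta}\lev{X_k-X_0}$ and $\Lambda(h)=E_+[\min\{\tau,h\}^2]$. We show that, for $h\ge1$,
\begin{equation}\label{height}
E_0(M+r_0;\ M<h,\ \beta<\infty)\le C\Lambda(h).
\end{equation}
Fix $t\ge1$ and $u>0$. Suppose that the walk restarted at $\gamma_u$ has $\beta<\infty$ and $t\le M<2t$. It then descends by more than $t$ between two consecutive ladder times. So some ladder time with level in $[u,u+2t+2r_0]$ comes at least $t/r_0$ steps after the preceding one. The first such time is a regeneration time with conditional probability $p$, and it then ends a slab of duration at least $t/r_0$. By (F) and \eqref{renewal},
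\[pP_0(t\le M<2t,\ \beta<\infty)\le P_0(\lev{X_{\tau_1}}\ge u)+Ct\,P_+(\tau\ge t/r_0).\]
Let $u\to\infty$, multiply by $t$, and sum over the powers of two $t\le h$. This gives \eqref{height}.

\smallskip
\emph{Step 4: windows without regeneration.} For $t>0$ let $F(t,h)$ be the event that after each ladder time with level in $[t,t+h)$, the walk goes below that level before time $\gamma_{t+2h}$. It is determined by the path up to $\gamma_{t+2h}$. We claim that, for $h\ge2r_0$,
\begin{equation}\label{window}
P_0\bigl(F(t,h)\,\big|\,X_0,\dots,X_{\gamma_t}\bigr)\le C\Lambda(2h)/h.
\end{equation}
Let $\sigma_1=\gamma_t$. If the walk restarted at $\sigma_i$ backtracks, let $M^i$ be the height it gains before doing so, and let $\sigma_{i+1}$ be the first ladder time after that. Otherwise put $\sigma_{i+1}=\infty$. We have $\lev{X_{\sigma_{i+1}}}\le\lev{X_{\sigma_i}}+M^i+r_0$. So on $F(t,h)$, a.s.,
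\[\sum_i(M^i+r_0)\ind\{\sigma_{i+1}<\infty,\ M^i<2h\}\ge h-r_0.\]
By (F) and \eqref{height}, the sum has conditional mean at most $Cp^{-1}\Lambda(2h)$. Markov's inequality gives \eqref{window}.

\smallskip
\emph{Step 5: conclusion.} Let $n$ be large and $h=sn/10$. Suppose that $G_n$ occurs and $(n,2n]$ contains no regeneration time. On $G_n$, every ladder time with level in $[12h,16h)$ lies in $(n,2n]$, so it is followed by a backtrack. Also, on $G_n$ the walk stays above level $13h$ after $\gamma_{14h}$, and above level $16h$ after $\gamma_{17h}$. Hence both $F(12h,h)$ and $F(15h,h)$ occur. Applying \eqref{window} twice,
\[P_+\bigl(\text{no regeneration time in }(n,2n]\bigr)\le P_+(G_n^c)+C(\Lambda(n)/n)^2.\]
The left-hand side is at least
\[\sum_{k\ge0}P_+(\tau_k\le n)\,P_+(\tau>2n)\ge \frac{n\,P_+(\tau>2n)}{E_+(\tau)},\]
by Wald's identity. Sum over $n\le N/2$ and use \eqref{complete} to get
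\begin{equation}\label{boot}
\Lambda(N)\le C+C\sum_{n<N}\bigl(\Lambda(n)/n\bigr)^2.
\end{equation}
Since $E_+(\tau)<\infty$, we have $\Lambda(n)/n\to0$. So \eqref{boot} implies $\Lambda(N)\le C+\frac14\sum_{n<N}\Lambda(n)/n$, and Gronwall's inequality gives $\Lambda(N)\le CN^{1/4}$. The series in \eqref{boot} therefore converges, and $\Lambda$ is bounded. That is, $E_+(\tau^2)<\infty$.
\end{proof}

\appendix
\section{Separating two walks}

The next lemma is the only place where the second half of (R) is used. A nondegeneracy statement of this kind, for bounded steps, is proved in \cite{RS09}. Recall that $a\in\cJ$ has $\lev a>0$.

\begin{lemma}\label{separate}
Assume {\rm(R)}. For all $x,x'\in\Z^d$ and $L<\infty$ there is a level $t\geq\max\{\lev x,\lev{x'}\}$ such that, with positive $P_{x,x'}$-probability, both walks reach level $t$ without backtracking, $O_t<\lev a$, and $|Y_t|\ge L$.
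\end{lemma}

\begin{proof}
Let $z,z'$ be as in (R). A pair of finite paths has positive probability if, at every site, the set of steps the two paths take from it is either a single element of $\cJ$ or $\{z,z'\}$. We construct such a pair.

Suppose first that $x-x'\notin\Z a$. Take $b\in\cJ\setminus\R a$ and a linear functional $\lambda$ with $\lambda(a)=0$ and $\lambda(b)=1$. Say $\lambda(x)\ge\lambda(x')$. Let $X'$ take only $a$-steps. Let $X$ take $m$ steps $a$, then $k$ steps $b$, and then only $a$-steps. The paths are disjoint and self-avoiding. Given $k$, there is no backtracking if $m$ is large. Stop both paths at a high level $t$. Then $O_t<\lev a$ and $\lambda(Y_t)\ge k$, and $k$ is arbitrary.

If $x-x'\in\Z a$, the lower walk takes $a$-steps until it reaches the starting point of the other. So we may assume $x=x'$. It is enough to bring the walks, without backtracking, to two distinct lines parallel to $a$, along which they can continue by $a$-steps. Once they are above all sites used earlier, the first case applies. The walks begin with a long common run of $a$-steps, which rules out backtracking, and then split at a site $o$ by the steps $z$ and $z'$.

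If none of $z$, $z'$, $z-z'$ lies in $\R a$, let $o$ be the end of the common run. The three lines parallel to $a$ through $o$, $o+z$ and $o+z'$ are distinct, and we are done.

Otherwise we can choose $b\in\cJ\setminus\R a$ so that each of $z,z'$ lies in $\R a$ or in $b+\R a$. Take for $b$ one of $z,z'$ that is not in $\R a$, if there is one, and any element of $\cJ\setminus\R a$ if not. End the common run at $o-b$, and let both walks step to $o$ and split there. A walk that lands on $o+\R a$ is not at $o$, and it next takes one step $b$. The walks are now at distinct points of the line $o+b+\R a$. The lower one takes another step $b$. From then on they take $a$-steps along $o+b+\R a$ and $o+2b+\R a$, and neither meets a site from which a different step was taken.
\end{proof}

\end{document}
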